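\documentclass[12pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem*{Question}{Question}
\newtheorem{Def}{Definition}[section]
\newtheorem{Lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand\emp\varnothing
\newcommand\RR{{\mathbb R}}
\newcommand\RP{{\mathbb{RP}}}
\newcommand\EE{{\mathbb E}}
\newcommand\lchi{\mathop{\ell\chi}\nolimits}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\dist{dist}

\begin{document}

\title{Topologically highly chromatic graphs of subexponential size without short odd cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  The standard graphs without short odd cycles whose chromatic number is certified by the Borsuk--Ulam theorem have exponentially many vertices in terms of that number. We show that this is not forced. For every fixed $r$ we construct topologically $n$-chromatic graphs on $\exp\bigl(O(n^{1-1/(2r+1)}\ln n)\bigr)$ vertices in which all balls of radius $r$ are bipartite. For every fixed $k\geq 3$, the same construction gives flag triangulations of $\RP^m$ on $\exp\bigl(O(m^{1-1/k}\ln m)\bigr)$ vertices with no noncontractible loop of $k$ or fewer edges. Conversely, any graph of this kind needs $\exp\bigl(\Omega((nr^2)^{1/3})\bigr)$ vertices for $r\leq n$. The main tool is a dissection of the boundary of a cube into boxes. Each box is thin in few coordinates, but any $k$ boxes are thin in a common one.
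\end{abstract}

\section{Introduction}

All graphs below are finite and simple, and $\chi(G)$ is the chromatic number of~$G$. The letter $C$ stands for positive absolute constants, not necessarily the same in different places.

\begin{Def}
  The {\em $r$-local chromatic number} $\lchi_r(G)$ is the largest chromatic number of a subgraph induced by a ball of radius $r$ in~$G$.
\end{Def}

In particular, $\lchi_r(G)\leq 2$ holds exactly when $G$ has no odd cycle of length at most $2r+1$.

Kierstead, Szemer\'edi, and Trotter~\cite{kst} proved that $\chi(G)\leq n(c-1)+1$ whenever $\lchi_r(G)\leq c$ and $G$ has at most $\lfloor r/(2n)\rfloor^n$ vertices. For fixed $n$ and $c$, the exponent of $r$ is the right one. For $c=2$ this follows from the constructions of Schrijver~\cite{schrijver} and Stiebitz~\cite{stie}. The general case is due to Bogdanov~\cite{bogd}, whose graphs have $\lchi_r\leq c$, $\chi\geq n(c-1)+1$, and $\bigl((2rc+1)^n-1\bigr)/(2r)$ vertices. In all these examples the chromatic number is large for the following reason.

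\begin{Def}
  A graph $G=(V,E)$ is {\em topologically $n$-chromatic} if the sphere $S^{n-2}$ can be covered by closed sets $A_v$, $v\in V$, so that $u$ and $v$ are adjacent whenever $A_u\cap(-A_v)\neq\emp$.
\end{Def}

The Lusternik--Schnirelmann form of the Borsuk--Ulam theorem gives $\chi(G)\geq n$ for such a graph. The class contains every graph for which Lov\'asz's neighborhood complex bound~\cite{lovasz} gives $\chi(G)\geq n$; see~\cite{mat,st}.

Now fix $r$ and let $n$ grow. The smallest $n$-chromatic graph with $\lchi_r\leq 2$ has $n^{\Theta(r)}$ vertices, by the probabilistic construction of Erd\H os~\cite{erdos} and the lower bound in~\cite{bogd2}. The topological examples above are exponential in $n$, and so are all others known to us, even if only triangles are forbidden.

\begin{Question}
  Must a topologically $n$-chromatic graph without short odd cycles have exponentially many vertices?
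\end{Question}

This is essentially a systolic problem. The {\em edge-systole} of a simplicial complex is the least number of edges in a noncontractible closed path. Avvakumov and Karasev~\cite{ak} bounded the number of vertices of a triangulation of $\RP^m$ from below in terms of its edge-systole. For a fixed edge-systole their bound is polynomial in $m$. With no condition on the systole, Adiprasito, Avvakumov, and Karasev~\cite{aak} found triangulations with $\exp\bigl(O(\sqrt m\ln m)\bigr)$ vertices; see also~\cite{fpp}. A lower bound $\exp\bigl(\Omega(\sqrt m)\bigr)$ has been announced in~\cite{frick}. The construction in~\cite{aak} guarantees only edge-systole at least $3$, which does not suffice to exclude triangles from the corresponding graph. We know of no earlier subexponential example with edge-systole at least $4$, and of no subexponential {\em flag} triangulation of $\RP^m$. (A complex is flag if every set of pairwise adjacent vertices is a simplex.)

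We answer the question in the negative for every $r$, in both languages.

\begin{Theorem}
  \label{th-graph}
  For all integers $n\geq 3$ and $r\geq 1$ there exists a topologically $n$-chromatic graph $G=(V,E)$ such that $\lchi_r(G)\leq 2$ and
  $$
    \ln|V|\leq C\,n^{1-\frac1{2r+1}}\bigl(r\ln(2r)+\ln n\bigr).
  $$
\end{Theorem}

\begin{Theorem}
  \label{th-tri}
  For all integers $m\geq 2$ and $k\geq 2$ the space $\RP^m$ has a triangulation with edge-systole greater than $k$ whose number $N$ of vertices satisfies
  $$
    \ln N\leq C\,m^{1-\frac1k}\bigl(k\ln k+\ln m\bigr).
  $$
  For $k\geq 3$ this triangulation is flag.
\end{Theorem}

Thus $\RP^m$ has a flag triangulation with $\exp\bigl(O(m^{2/3}\ln m)\bigr)$ vertices. Also, the edge-systole can be as large as $\ln m/(2\ln\ln m)$ while the number of vertices is $e^{o(m)}$.

The last fact has a consequence in metric geometry. For a compact metric space $X$, let $\mathrm{HC}_m(X)$ be the infimum of $\sum_i(\diam X_i)^m$ over all coverings $\{X_i\}$ of $X$. Let $\mathrm{UW}_{m-1}(X)$ be the infimum of those $w$ for which $X$ has an open covering of multiplicity at most $m$ by sets of diameter at most $w$. It is known~\cite{llnr,nab} that $\mathrm{UW}_{m-1}(X)\leq a_m\mathrm{HC}_m(X)^{1/m}$, where $a_m$ depends only on $m$. This is a continuous relative of the theorem of Kierstead, Szemer\'edi, and Trotter.

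\begin{Cor}
  \label{cor-width}
  The constants $a_m$ cannot be bounded. More precisely, for all large $m$ they must satisfy $a_m\geq \ln m/(30\ln\ln m)$.
\end{Cor}

In the other direction, the topological method never reaches the polynomial size of the random examples.

\begin{Theorem}
  \label{th-lower}
  Let $n\geq3$ and $r\geq1$. If a topologically $n$-chromatic graph $G$ has $N$ vertices and $\lchi_r(G)\leq 2$, then
  $$
    n\leq C\Bigl(1+\frac{\ln N}r\Bigr)^2\ln N.
  $$
  The same inequality holds for a triangulation of $\RP^n$ with $N$ vertices and edge-systole greater than $r$.
\end{Theorem}

So for fixed $r$ and large $n$ the smallest topologically $n$-chromatic graph with $\lchi_r\leq 2$ has between $\exp(n^{\alpha})$ and $\exp(n^{\beta})$ vertices, for some constants $0<\alpha<\beta<1$. We do not determine the exact exponent. For bounded $r$ the bound announced in~\cite{frick}, which we do not use, is stronger than Theorem~\ref{th-lower} for triangulations. Ours is the stronger one for $n^{1/4}\ll r\leq n$.

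The idea of recording one group of coordinates completely, and a single coordinate in each of the other groups, comes from~\cite{aak}. Our construction for $k=2$ is a variant of theirs. What is new is a recursive form of this idea that controls chains of any given length, together with the use of boxes, which yields flagness. Theorem~\ref{th-lower} rests on Maurey's sampling argument~\cite{pisier} and the Johnson--Lindenstrauss lemma~\cite{jl}.

Section~\ref{sec-top} reduces the problem to one on coverings of spheres. The covering is described in Section~\ref{sec-constr} and analyzed in Section~\ref{sec-prop}. Theorems~\ref{th-graph} and~\ref{th-tri} and Corollary~\ref{cor-width} are derived in Section~\ref{sec-proof}, and Theorem~\ref{th-lower} is proved in Section~\ref{sec-lower}.

\section{Topological background}
\label{sec-top}

We use the Borsuk--Ulam theorem in the following form: there is no odd continuous map $S^m\to\RR^m\setminus\{0\}$. We also use that every free simplicial $\mathbb Z_2$-complex of dimension at most $m-1$ has an equivariant map to $S^{m-1}$. Both facts can be found in~\cite{mat}. The polyhedron of a complex $\mathsf K$ is denoted by $\|\mathsf K\|$.

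\subsection{Wide coverings}

A {\em symmetric covering} of $S^m$ is a finite family $\{U_v\colon v\in V\}$ of nonempty closed sets with union $S^m$, together with an involution $v\mapsto\bar v$ of $V$ such that $U_{\bar v}=-U_v$. A {\em chain of length $\ell$} is a sequence $v_0,\dots,v_\ell$ such that $U_{v_{j-1}}\cap U_{v_j}\neq\emp$ for $j=1,\dots,\ell$. Repetitions are allowed, so a chain can always be lengthened without changing its ends.

\begin{Def}
  A symmetric covering is {\em $k$-wide} if no chain of length $k$ joins an index $v$ to~$\bar v$.
\end{Def}

\begin{Lemma}
  \label{lem-graph}
  Let $n\geq 3$ and $r\geq 1$.

  (i) If $S^{n-2}$ has a $(2r+1)$-wide covering by $N$ sets, then there is a topologically $n$-chromatic graph $G$ on $N$ vertices with $\lchi_r(G)\leq 2$.

  (ii) If there is a topologically $n$-chromatic graph $G$ on $N$ vertices with $\lchi_r(G)\leq 2$, then $S^{n-2}$ has an $(r+1)$-wide covering by at most $2N$ sets.
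\end{Lemma}

\begin{proof}
  (i) Join $u$ and $v$ if $U_u\cap U_{\bar v}\neq\emp$. Consider a closed walk $v_0,v_1,\dots,v_\ell=v_0$ of odd length. Then $v_0,\bar v_1,v_2,\dots,\bar v_\ell$ is a chain from $v_0$ to $\bar v_0$, so $\ell>2r+1$. Hence the graph has neither loops nor odd cycles of length at most $2r+1$. The sets $U_v$ themselves show that it is topologically $n$-chromatic.

  (ii) Take the nonempty sets among $+A_v$ and $-A_v$. If $A_u$ meets $-A_v$, then $u$ and $v$ are adjacent. If $x\in A_u\cap A_v$, then $-x\in A_w$ for some $w$, and $w$ is adjacent to both $u$ and $v$. So a step of a chain gives a walk of length $1$ in $G$ if it changes the sign, and a walk of length $2$ otherwise. A chain of length $r+1$ from $+A_v$ to $-A_v$ would thus give an odd closed walk of length at most $2r+1$, which is impossible.
\end{proof}

\subsection{Dissections and their nerves}

Let $R$ be a positive integer, and let $\Sigma$ be the boundary of the cube $[-R,R]^n$, $n\geq 2$. We identify $\Sigma$ with $S^{n-1}$ by the central projection. A {\em box} is a product of $n$ closed intervals, some of which may be points.

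A {\em cutting tree} of a facet $F$ of the cube is a finite rooted binary tree whose nodes are boxes. Its root is $F$. Each node other than a leaf is cut into its two children by a hyperplane $x_i=\theta$, where $\theta$ is an interior point of the $i$th interval of this node.

A {\em dissection} of $\Sigma$ consists of a cutting tree for every facet, the trees of opposite facets being reflections of each other in the origin. The leaves of the trees are called {\em bricks}; they form a symmetric covering of $\Sigma$. A dissection is {\em integral} if all the numbers $\theta$ are integers. It is {\em generic} if no two nodes, of the same tree or of different trees, are cut by the same hyperplane.

\begin{Lemma}
  \label{lem-perturb}
  If $\Sigma$ has a $k$-wide integral dissection, then it has a $k$-wide generic dissection with the same number of bricks.
\end{Lemma}

\begin{proof}
  In the trees of the facets $x_i=R$, change each number $\theta$ by less than $1/2$ so that their absolute values become distinct and nonzero. Change the other trees symmetrically. Each cut was at distance at least $1$ from the ends of the interval it divides, so it remains interior to that interval. Thus we obtain a generic dissection. Two bricks that were disjoint were separated by a gap of at least $1$ in some coordinate, so they remain disjoint. Hence no new chains appear.
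\end{proof}

The {\em nerve} of a dissection is the simplicial complex whose vertices are the bricks and whose simplices are the sets of bricks having a common point.

\begin{Lemma}
  \label{lem-nerve}
  The nerve $\mathsf K$ of a generic dissection is a flag complex, and there is a piecewise linear homeomorphism $\|\mathsf K\|\to\Sigma$ carrying the involution $B\mapsto -B$ to the antipodal map.
\end{Lemma}

\begin{proof}
  Pairwise intersecting intervals have a common point. Hence so do pairwise intersecting boxes, and $\mathsf K$ is flag.

  For a nonempty simplex $\sigma\in\mathsf K$, let $B_\sigma$ be the intersection of its bricks; this is a box. For $x\in\Sigma$, let $\sigma(x)$ be the set of all bricks containing $x$. We claim that
  \begin{equation}
    \label{eq-relint}
    \text{a point $x\in B_\sigma$ is in the relative interior of $B_\sigma$ if and only if $\sigma=\sigma(x)$.}
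  \end{equation}

  Fix $x$ and consider only the nodes that contain $x$; they form a forest with leaf set $\sigma(x)$. Call such a node a {\em fork} if its hyperplane passes through $x$, that is, if both its children contain~$x$. Assign to each fork the coordinate along which it is cut, and to each root the coordinate that is constant on it.

  These coordinates are all distinct. Indeed, $|x_i|=R$ for the coordinate of a root, and $|x_i|<R$ for that of a fork. Two roots with the same coordinate would be opposite facets. Two forks with the same coordinate would be cut by the same hyperplane.

  Near $x$, the box $B_\sigma$ is therefore described by the following independent conditions.
  \begin{itemize}
    \item The coordinate of a root is constant if its tree contains a brick of $\sigma$. Otherwise it is restricted to one side of its value at $x$, by the inequality $|x_i|\leq R$.
    \item The coordinate of a fork is constant if both children lead to bricks of $\sigma$. It is restricted to one side if exactly one child does, and it is free if neither does.
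    \item All other coordinates are free.
  \end{itemize}
  The point $x$ is in the relative interior exactly when there are no one-sided conditions. If $\sigma=\sigma(x)$, there are none. Otherwise, take a brick $B\in\sigma(x)\setminus\sigma$. If the tree of $B$ contains no brick of $\sigma$, then its root gives a one-sided condition. If it contains one, consider the last node on the path from the root to $B$ that leads to a brick of $\sigma$. This node is a fork giving a one-sided condition. This proves~\eqref{eq-relint}.

  By~\eqref{eq-relint}, the relative interiors of the boxes $B_\sigma$ partition $\Sigma$, and the relative boundary of $B_\sigma$ is the union of the boxes $B_\tau$ with $\tau\supsetneq\sigma$. Triangulate the boxes $B_\sigma$ in the order of decreasing $|\sigma|$, each as the cone from its center over its already triangulated relative boundary. The result is a centrally symmetric triangulation of $\Sigma$. Its simplices correspond to the sequences $\sigma_0\subsetneq\dots\subsetneq\sigma_j$ of nonempty simplices of $\mathsf K$. So it is equivariantly isomorphic to the barycentric subdivision of~$\mathsf K$.
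\end{proof}

\section{The main construction}
\label{sec-constr}

Fix integers $n\geq 2$ and $k\geq 2$, and put
$$
  R=2k+2,\qquad s=\lceil n^{1/k}\rceil.
$$
Label the coordinates of $\RR^n$ by the lexicographically first $n$ words of length $k$ over the alphabet $\{1,\dots,s\}$. A {\em prefix} is an initial segment of one of these words, possibly empty or complete. The {\em successors} of a prefix are the prefixes obtained from it by appending one letter. Prefixes of length $k-1$ are called {\em blocks}. There are $\lceil n/s\rceil$ blocks, and the successors of a block are coordinates. For a prefix $w$ we write
$$
  M_w(x)=\max\{|x_i|\colon\text{the word $i$ begins with $w$}\}.
$$

We describe the cutting tree of a facet on which some coordinate equals $R$ as a sequence of questions about an unknown point $x$ of this facet. We may assume that the other coordinates of $x$ are not integers. Each question compares a coordinate with an integer. A question whose answer is already known is skipped, and every other question cuts the current box in two. Along the way we define, for each prefix $w$ of length less than $k$, an integer $h(w)$ and a successor $p(w)$ of~$w$.

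\medskip
\noindent{\it Step 1.} Treat the blocks one by one. For a block $w$, let $h$ run through $R-1,R-2,\dots,1$. For each $h$, go through the successors $i$ of $w$ and ask whether $x_i>h$ and whether $x_i<-h$. At the first positive answer, set $h(w)=h$ and $p(w)=i$, and pass to the next block. If all the answers are negative, set $h(w)=0$ and let $p(w)$ be the first successor of $w$.

\medskip
\noindent{\it Step 2.} Treat the shorter prefixes in the order of decreasing length, asking no questions. Let $h(w)$ be the largest value of $h$ on the successors of $w$, and let $p(w)$ be the first successor with this value.

\medskip
\noindent{\it Step 3.} Say that a coordinate $i$ is {\em watched} if the word $i$ begins with $p(w)$ for at least one prefix $w$ of length less than $k$. Compare each watched coordinate with all the integers $-R+1,\dots,R-1$.

\medskip
Reflecting these trees in the origin, we obtain an integral dissection $\mathcal D$ of $\Sigma$. A brick $B$ of a facet $x_i=R$ is the closure of the set of points giving the same answers, so it determines functions $h_B$ and $p_B$ and a set of watched coordinates. The brick $-B$ receives the same data. Every brick $B$ of $\mathcal D$ has the following properties.
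\begin{itemize}
  \item[(a)] For each prefix $w$ of length less than $k$ and all $x\in B$, we have $h_B(w)\leq M_w(x)\leq h_B(w)+1$.
  \item[(b)] If $w$ is a block, then $|x_{p_B(w)}|\geq h_B(w)$ for all $x\in B$. If $w$ is shorter than a block, then $h_B(p_B(w))=h_B(w)$.
  \item[(c)] On $B$, each watched coordinate ranges over an interval of length at most~$1$.
\end{itemize}
For a block, the upper bound in~(a) holds because either $h_B(w)=R-1$, or all questions with $h=h_B(w)+1$ were answered negatively. For a shorter prefix, (a) follows by taking the maximum over its successors. The remaining statements are immediate from the construction.

\section{The properties of the construction}
\label{sec-prop}

We begin by counting the bricks.

\begin{Lemma}
  \label{lem-count}
  The number $N$ of bricks of $\mathcal D$ satisfies $\ln N\leq Cn^{1-1/k}(k\ln k+\ln n)$.
\end{Lemma}

\begin{proof}
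  There are at most $s^j$ prefixes $w$ of length $j$, and at most $s^{k-j-1}$ coordinates begin with $p(w)$. So a brick watches at most $W=\min\{n,ks^{k-1}\}$ coordinates. If $n^{1/k}\leq k$, then $n\leq kn^{1-1/k}$. Otherwise $s\leq(1+1/k)n^{1/k}$, and hence $s^{k-1}\leq 3n^{1-1/k}$. In both cases $W\leq 3kn^{1-1/k}$.

  In Step~1, the answers for one block are determined by the first positive answer, if there is one. This leaves at most $2Rs$ possibilities per block. The outcome of Step~1 determines the set of watched coordinates. In Step~3 there are at most $2R$ possibilities for each of them. Since the cube has $2n$ facets,
  $$
    N\leq 2n\,(2Rs)^{\lceil n/s\rceil}\,(2R)^{W}.
  $$
  It remains to use $\lceil n/s\rceil\leq 2n^{1-1/k}$, $s\leq 2n^{1/k}$, and $R=2k+2$.
\end{proof}

The next lemma is the key point. A single brick watches few coordinates, but $k$ bricks can choose a common one, each supplying one letter of its label.

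\begin{Lemma}
  \label{lem-wide}
  The dissection $\mathcal D$ is $k$-wide.
\end{Lemma}

\begin{proof}
  Suppose that $B_0,B_1,\dots,B_k=-B_0$ is a chain of bricks. Let $w_0$ be the empty word, and define
  $$
    w_{j+1}=p_{B_j}(w_j),\qquad j=0,1,\dots,k-1.
  $$
  The word $i=w_k$ is a coordinate. It begins with $p_{B_j}(w_j)$ for each $j<k$, so it is watched by all the bricks $B_0,\dots,B_{k-1}$. It is also watched by $B_k$, which has the same data as $B_0$.

  We show that this coordinate is far from zero on $B_{k-1}$. Since $M_{w_0}=R$ on $\Sigma$, property~(a) gives $h_{B_0}(w_0)\geq R-1$. For $j\leq k-2$, take a point $x\in B_j\cap B_{j+1}$. By (a) and~(b),
  $$
    h_{B_{j+1}}(w_{j+1})\geq M_{w_{j+1}}(x)-1\geq h_{B_j}(w_{j+1})-1=h_{B_j}(w_j)-1.
  $$
  Consequently $h_{B_{k-1}}(w_{k-1})\geq R-k=k+2$. By~(b), we have $|x_i|\geq k+2$ on $B_{k-1}$.

  Now project the bricks $B_0,\dots,B_k$ to the $i$th axis. By~(c), we get $k+1$ intervals of length at most $1$, and consecutive intervals meet. So their union is an interval of length at most $k+1$. It contains the projections of $B_0$ and $-B_0$, and hence contains $0$. It also contains a number of absolute value at least $k+2$. This is a contradiction.
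\end{proof}

\section{Proofs of Theorems~\ref{th-graph} and~\ref{th-tri}}
\label{sec-proof}

\begin{proof}[Proof of Theorem~\ref{th-graph}]
  Carry out the construction with $n-1$ coordinates and $k=2r+1$. By Lemma~\ref{lem-wide}, this gives a $(2r+1)$-wide covering of $S^{n-2}$. Lemma~\ref{lem-graph}(i) turns it into the required graph, and Lemma~\ref{lem-count} bounds the number of vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-tri}]
  Carry out the construction with $m+1$ coordinates, make it generic by Lemma~\ref{lem-perturb}, and let $\mathsf K$ be the nerve. By Lemma~\ref{lem-nerve}, it is a flag triangulation of $S^m$ on which the antipodal map acts simplicially; we write $v\mapsto\bar v$ for this action. The distance $d$ in the graph of $\mathsf K$ satisfies
  \begin{equation}
    \label{eq-far}
    d(v,\bar v)\geq k+1\geq 3\qquad\text{for every vertex $v$.}
  \end{equation}

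  Identify each vertex $v$ with $\bar v$. By~\eqref{eq-far}, no simplex has two vertices identified. Suppose that simplices $\sigma$ and $\tau$ get the same vertex set. Replacing $\tau$ by $\bar\tau$ if necessary, we may assume that they share a vertex. If $u\in\sigma$ and $\bar u\in\tau$, then $d(u,\bar u)\leq 2$, which is impossible. So $\sigma=\tau$. Thus the quotient is a simplicial complex, and it triangulates $\RP^m$.

  A noncontractible closed path in the quotient lifts to a path from some $v$ to $\bar v$, so it has more than $k$ edges. The number of vertices is bounded by Lemma~\ref{lem-count}.

  Finally, let $k\geq 3$, and take a set of pairwise adjacent vertices of the quotient. Lift one of them to a vertex $v$ of $\mathsf K$, and lift the others to neighbors of $v$. For two of these neighbors $u$ and $u'$, the vertex $u$ is adjacent to $u'$ or to $\bar u'$. The second case gives the path $u',v,u,\bar u'$, contradicting~\eqref{eq-far}. So the lifts are pairwise adjacent, and they form a simplex because $\mathsf K$ is flag.
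\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-width}]
  Let $m$ be large, put $k=\lfloor\ln m/(2\ln\ln m)\rfloor$, and take the complex $\mathsf K$ from the previous proof. Since $m^{1/k}\geq\ln^2m$ and $k\ln k\leq\ln m$, it has $e^{o(m)}$ vertices. For points $x,y\in\|\mathsf K\|$ with barycentric coordinates $x_v$ and $y_v$, put
  $$
    \rho(x,y)=\max_a\Bigl|\sum_v(x_v-y_v)\,d(v,a)\Bigr|+\max_v|x_v-y_v|,
  $$
  where $a$ and $v$ run over the vertices. This is a metric invariant under the antipodal map, and the star of each vertex has diameter at most $3$. Taking $a$ in the support of $x$ and using~\eqref{eq-far}, we see that $\rho(x,-x)\geq k-1$. Let $X$ be the quotient space, with the distance $\min\{\rho(x,y),\rho(x,-y)\}$. The images of the stars cover $X$, so $\mathrm{HC}_m(X)^{1/m}\leq 3+o(1)$.

  Suppose that $X$ has an open covering of multiplicity at most $m$ by sets of diameter at most $w<(k-1)/2$. We may assume that it is finite. For each of its sets $O$, fix a point $z$ above $O$. The preimage of $O$ splits into the set $O^+$ of its points within distance $w$ of $z$ and the set $O^-=-O^+$. These two sets are disjoint and relatively closed, hence open.

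  Take a partition of unity $\{\varphi_O\}$ subordinate to the covering. Send $x\in\|\mathsf K\|$ to the vector with coordinates $\pm\varphi_O(x)$, the sign being chosen according to whether $x\in O^+$ or $x\in O^-$. This is an odd continuous map from $S^m$ to the $(m-1)$-skeleton of the boundary of a cross-polytope. Such a map does not exist by the facts recalled in Section~\ref{sec-top}. Hence $\mathrm{UW}_{m-1}(X)\geq(k-1)/2$, and so $a_m\geq(1/12-o(1))\ln m/\ln\ln m$.
\end{proof}

\section{Proof of Theorem~\ref{th-lower}}
\label{sec-lower}

We need the following consequence of the Johnson--Lindenstrauss lemma~\cite{jl}. Let $P$ be a finite set of at least two vectors of norm at most $2$ in a Euclidean space. Then there is a linear map $T$ to $\RR^L$, with $L\leq C\ln|P|$, such that
\begin{equation}
  \label{eq-jl}
  \bigl|\langle Tp,Tp'\rangle-\langle p,p'\rangle\bigr|<1/2\qquad\text{for all $p,p'\in P$.}
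\end{equation}
Indeed, it suffices to preserve the squared norms of all vectors $p\pm p'$ up to a factor of $1\pm1/10$.

\begin{Lemma}
  \label{lem-lower}
  Let $m\geq1$ and $k\geq 2$. If $S^m$ has a $k$-wide covering by $N$ sets, then
  $$
    m\leq C\Bigl(1+\frac{\ln N}k\Bigr)^2\ln N.
  $$
\end{Lemma}

\begin{proof}
  Let $\{U_v\colon v\in V\}$ be the covering, and let $d(u,v)$ be the least length of a chain from $u$ to $v$. It is finite because the sphere is connected. Define vectors $f_v\in\RR^V$ by
  $$
    f_v(a)=d(v,\bar a)-d(v,a).
  $$
  We have $f_{\bar v}=-f_v$ and $f_v(\bar a)=-f_v(a)$. If $U_u$ meets $U_v$, then $|f_u(a)-f_v(a)|\leq 2$ for all $a$, and $f_v(u)\geq k-1$.

  Choose $\eta>0$ so that any two disjoint sets of the covering are more than $2\eta$ apart. For $x\in S^m$, let $\lambda(x)$ be the probability distribution on $V$ with $\lambda_v(x)$ proportional to $\max\{0,\eta-\dist(x,U_v)\}$. The sets indexed by its support pairwise intersect. Put $F_x=\sum_v\lambda_v(x)f_v$. This vector depends continuously on $x$, and
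  \begin{equation}
    \label{eq-F}
    F_{-x}=-F_x,\qquad \max_aF_x(a)\geq k-1.
  \end{equation}

  Let $\beta=\ln(2N)/(k-1)$. For a vector $f\in\RR^V$ with $f(\bar a)=-f(a)$, write $e^{\beta f}$ for the vector with coordinates $e^{\beta f(a)}$, and put
  $$
    \Phi(f)=\frac{e^{\beta f}}{|e^{\beta f}|},\qquad \Psi(f)=\Phi(f)-\Phi(-f),
  $$
  where $|\cdot|$ is the Euclidean norm. Notice that $\Phi(-f)$ is obtained from $\Phi(f)$ by the permutation $a\mapsto\bar a$ of the coordinates. By~\eqref{eq-F},
  $$
    \langle\Phi(F_x),\Phi(-F_x)\rangle=\frac N{\sum_ae^{2\beta F_x(a)}}\leq Ne^{-2\beta(k-1)}\leq\frac12.
  $$
  So the map $\psi(x)=\Psi(F_x)$ is continuous and odd, and $|\psi(x)|\geq 1$ for all $x$.

  Next we approximate the image of $\psi$ by a small set. Put $M=\lceil2^{12}\beta^2\rceil$, and let $P$ consist of all vectors $\Psi(g)$ with $g=(f_{v_1}+\dots+f_{v_M})/M$ and $v_1,\dots,v_M\in V$. Then $P=-P$, $|P|\leq N^M$, and all vectors of $P$ have norm at most $2$. We claim that every $\psi(x)$ is within distance $1/8$ of $P$.

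  Choose $v_1,\dots,v_M$ independently with distribution $\lambda(x)$. For each $a$, the difference $\Delta=g(a)-F_x(a)$ is the average of $M$ independent random variables, each with mean zero and with values in an interval of length $2$. Hoeffding's lemma gives $\EE e^{2\beta\Delta}\leq e^{2\beta^2/M}$, and Jensen's inequality gives $\EE e^{\beta\Delta}\geq 1$. Hence
  $$
    \EE\bigl(e^{\beta\Delta}-1\bigr)^2\leq e^{2\beta^2/M}-1\leq 2^{-10}.
  $$
  Multiplying by $e^{2\beta F_x(a)}$ and summing over $a$, we see that some outcome $g$ satisfies
  $$
    |e^{\beta g}-e^{\beta F_x}|\leq 2^{-5}|e^{\beta F_x}|.
  $$
  Then $|\Phi(g)-\Phi(F_x)|\leq 2^{-4}$, and so $|\Psi(g)-\psi(x)|\leq 1/8$. This proves the claim. In particular, $P$ contains a nonzero vector, so $|P|\geq2$.

  Take a map $T$ as in~\eqref{eq-jl}, and define an odd continuous map $\Theta\colon S^m\to\RR^L$ by
  $$
    \Theta(x)=\sum_{p\in P}\max\bigl\{0,\tfrac14-|\psi(x)-p|\bigr\}\,Tp.
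  $$
  By the claim, at least one coefficient is positive. If $p$ and $p'$ have positive coefficients, then
  $$
    \langle p,p'\rangle=\Bigl|\frac{p+p'}2\Bigr|^2-\Bigl|\frac{p-p'}2\Bigr|^2\geq\frac9{16}-\frac1{16}=\frac12,
  $$
  and therefore $\langle Tp,Tp'\rangle>0$. So $\Theta$ does not vanish, and the Borsuk--Ulam theorem gives
  $$
    m<L\leq CM\ln N.
  $$
  Since $\beta\leq 4\ln N/k$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-lower}]
  For a graph, apply Lemma~\ref{lem-lower} to the covering given by Lemma~\ref{lem-graph}(ii).

  For a triangulation of $\RP^n$, put $k=\max\{r,2\}$. The edge-systole is greater than $k$, since it is at least $3$ in any simplicial complex. Lift the triangulation to $S^n$, and take the closed stars of its $2N$ vertices in the barycentric subdivision. Two such stars meet only if their vertices coincide or are adjacent. So they form a $k$-wide covering, and Lemma~\ref{lem-lower} applies again.
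\end{proof}

\end{document}
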